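\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Sscr}{\mathcal{S}}
\newcommand{\Tscr}{\mathcal{T}}
\newcommand{\Vscr}{\mathcal{V}}

\begin{document}
\title{Large Banach--Mazur Distances for Spaces with Unconditional Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two $n$-dimensional normed spaces can be at Banach--Mazur distance of order $n$,
but the distance is $O(\sqrt n)$ when both have a $1$-symmetric basis. For spaces
with a $1$-unconditional basis, studied by Lindenstrauss and Szankowski in 1986,
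the largest distance has been conjectured to be close to $\sqrt n$ as well. We
construct two such spaces at distance $n^{7/13-o(1)}$, over either the real or the
complex scalars. The norms are built from a bounded number of random partitions of
the coordinates. The lower bound holds for every isomorphism, however badly
conditioned, and more generally for every factorization of an operator with a large
diagonal. The proof attaches an entropy function to the entries that carry this
diagonal, and reduces the problem to four inequalities for that function. A matching
upper bound shows that $7/13$ is the exact exponent of the construction.
\end{abstract}

\section{Introduction}\label{sec:intro}

The Banach--Mazur distance
\[
d(X,Y)=\inf\{\|\Theta\|\,\|\Theta^{-1}\| : \Theta:Y\to X \text{ is an isomorphism}\}
\]
is the standard way to compare two normed spaces of the same dimension $n$.
Accounts of the subject are given by \citet{TJ89}, \citet{GM01} and \citet{LS26}.
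The theorem of \citet{John48} gives $d(X,Y)\le n$, and \citet{Glu81} showed with
random polytopes that this order is attained. Symmetry changes the answer. If both
norms are invariant under permutations and sign changes of the coordinates, then
$d(X,Y)\le C\sqrt n$ \citep{TJ83}, which is the order of $d(\ell_1^n,\ell_2^n)$.

Between these two classes lie the spaces with a \emph{$1$-unconditional basis},
whose norm depends only on the absolute values of the coordinates. These are the
finite-dimensional Banach lattices. Put
\[
D_n=\sup\{d(X,Y): X \text{ and } Y \text{ are $n$-dimensional and have
$1$-unconditional bases}\}.
\]
\citet{LS86} proved that $D_n\le n^{\alpha_{\rm LS}+o(1)}$ with an exponent
$\alpha_{\rm LS}\le 2/3$. It has been conjectured that the true order of $D_n$ is
close to $\sqrt n$ \citep[see][]{GM01}. We know of no published lower bound of
larger order than $\sqrt n$.

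A related line of work concerns the distance from an arbitrary space to the cube
or the cross-polytope \citep[e.g.,][]{Sza90,Tik19,FNY26}. Distances beyond $\sqrt n$
do occur there, but only one of the two spaces is required to be unconditional. Also
related is the weak distance of \citet{TJ84}, which is estimated from below through
traces of products of operators. Our argument starts from the diagonal of such a
product too, but it uses the diagonal entries individually and not only their sum.

We make three contributions. First, we prove that
\begin{equation}\label{eq:main}
D_n\ge n^{7/13-o(1)}=n^{1/2+1/26-o(1)},
\end{equation}
so the conjectured order fails by a power of $n$. We also show that $7/13$ is the
exact exponent for our pairs of spaces. We do not determine the exponent of $D_n$
itself.

Second, the obstruction is stronger than a distance bound. An operator on our space
$X$ with half of its diagonal entries of modulus at least one cannot be factored
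through our space $Y$ at a smaller cost. Nothing is assumed about the off-diagonal
entries or about the Euclidean singular values of the factors.

Finally, the proof needs no net in the space of operators, in contrast to arguments
of Gluskin type. Randomness only supplies partitions with three combinatorial
properties. After that, each factorization is summarized by a bounded number of
exponents which obey the rules of Shannon entropy, and \eqref{eq:main} follows from
a short computation with these exponents.

Section \ref{sec:setup} collects the facts about unconditional norms that we use.
Section \ref{sec:profile} introduces uniform sets and their entropy profiles. The
two spaces are constructed in Section \ref{sec:construct}, and the main results are
stated in Section \ref{sec:theory}. All proofs are in Appendix \ref{app:proofs}.

\section{Lattice Framework for Unconditional Spaces}\label{sec:setup}

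Let $\K$ be $\mathbb R$ or $\mathbb C$. By a \emph{lattice} we mean a space $\K^I$,
with $I$ finite, whose norm satisfies $\|x\|\le\|x'\|$ whenever $|x_i|\le|x_i'|$
for all $i$. Equivalently, the unit vector basis is $1$-unconditional. Duals are
taken with respect to the pairing $\sum_i x_ix_i'$, so the dual of a lattice is a
lattice and the adjoint of a matrix is its transpose. We write $\one_U$ for the
indicator of $U$, $[k]=\{1,\dots,k\}$ and $a_+=\max\{a,0\}$.

We need two facts. For a lattice $E$ and a nonempty set $U$ of coordinates, pairing
$\one_U$ with itself gives
\begin{equation}\label{eq:dual}
\|\one_U\|_{E^*}\ge |U|/\|\one_U\|_E .
\end{equation}
For an operator $\Theta=(\theta_{kl}):E\to F$ between lattices and a set $W$ of
coordinates of $E$,
\begin{equation}\label{eq:square}
\Big\|\Big(\big(\textstyle\sum_{l\in W}|\theta_{kl}|^2\big)^{1/2}\Big)_k\Big\|_F
\le\sqrt3\,\|\Theta\|\,\|\one_W\|_E .
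\end{equation}
This is the standard square function estimate \citep[Section 1.d]{LT79}. Indeed,
let $y$ have independent random signs on $W$ and vanish elsewhere. By Khintchine's
inequality, the vector on the left is coordinatewise at most
$\sqrt3\,\mathbb E|\Theta y|$, and
$\|\mathbb E|\Theta y|\|_F\le\mathbb E\|\Theta y\|_F\le\|\Theta\|\|\one_W\|_E$.
We call that vector the \emph{square function of $\Theta$ on $W$}.

\begin{definition}[Diagonal factorization]
Let $X=\K^I$ and $Y=\K^J$ be lattices. A diagonal factorization of $X$ through $Y$
is a pair of operators $A=(a_{ij}):Y\to X$ and $B=(b_{ji}):X\to Y$ such that
$|\sum_{j\in J}a_{ij}b_{ji}|\ge1$ for at least half of the indices $i\in I$. Its
cost is $\|A\|\,\|B\|$.
\end{definition}

An isomorphism and its inverse form a diagonal factorization, so a lower bound on
the cost is a lower bound on $d(X,Y)$. We refer to the elements of $I$ as
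\emph{rows} and to those of $J$ as \emph{columns}.

\section{Entropy Profiles via Uniform Sets}\label{sec:profile}

This section sets up the bookkeeping for the entries of a factorization. The link
between sets with equal fibres and entropy inequalities is due to \citet{Chan01},
and the reduction of arbitrary sets to nearly uniform ones is due to
\citet{ANSTV07}.

\subsection{Uniform sets}

Let $N\to\infty$ along a sequence, and let $\Gamma=\Gamma_N$ be nonempty finite
sets with $|\Gamma|\le N^{O(1)}$. Suppose that each $\Gamma$ carries a list $\Vscr$
of functions, called \emph{variables}, whose length does not depend on $N$. We
regard a subset $V\subset\Vscr$ as a single tuple-valued function on $\Gamma$.
Fibres are always understood to be nonempty.

\begin{definition}[Uniform sequence]
The sequence $\Gamma$ is uniform if, for every $V\subset\Vscr$, the ratio between
the sizes of the largest and the smallest fibre of $V$ is $N^{o(1)}$.
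\end{definition}

Any sequence becomes uniform after we pass to subsets of relative size $N^{-o(1)}$.
A short proof is included as Lemma \ref{lem:uniform}.

\subsection{Profiles and their rules}

\begin{definition}[Profile]
Let $\Gamma$ be uniform. Pass to a subsequence along which all the limits
\[
H(V)=\lim\log_N|V(\Gamma)|,\qquad V\subset\Vscr,
\]
exist. We call $H$ the profile of $\Gamma$. We write $H(V,V')=H(V\cup V')$ and
$H(V'\mid V)=H(V,V')-H(V)$.
\end{definition}

Every fibre of $V$ has $|\Gamma|N^{-H(V)+o(1)}$ points. Applying this to $V$ and to
$V\cup V'$ shows that
\begin{equation}\label{eq:count}
\text{on every fibre of $V$, the function $V'$ takes $N^{H(V'\mid V)+o(1)}$ values,}
\end{equation}
with $o(1)$ uniform over the fibres. Hence $H$ obeys the usual rules of entropy.
The chain rule holds by definition. By \eqref{eq:count}, we have
$0\le H(V'\mid V,V'')\le H(V'\mid V)$, and $H(V'\mid V)=0$ if $V'$ is a function
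of $V$. These rules are used below without comment.

\section{Construction of the Spaces}\label{sec:construct}

Fix an integer $m\ge14$ and put
\[
\eps=1/m,\qquad L=14m,\qquad \ell=14m^2 .
\]
Let $R_0$ be a set of $\ell+7m$ indices, and let $\Tscr$ be the family of its
subsets of size $6m$. Let $R_1$ be a set of $(L+2+|\Tscr|)\ell+7m$ further indices,
disjoint from $R_0$, and let $\Sscr$ be the family of its subsets of size $6m$. All
of these depend only on $m$. For a large integer $q$, put
\[
N=q^m,\qquad n=N^{13},\qquad I=[N^{12}]\times[N],\qquad J=[n].
\]
Unless stated otherwise, asymptotic notation refers to $q\to\infty$ with $m$ fixed.

\subsection{Colours and digits}

The first coordinate $p(i)\in[N^{12}]$ of a row $i$ is its \emph{block}. We give
each block $L$ colours, and we give each column one digit for every index in
$R_0\cup R_1$:
\[
c_t:[N^{12}]\to[N^6]\quad(t\in[L]),\qquad u_r:J\to[q]\quad(r\in R_0\cup R_1).
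\]
A row inherits the colours of its block, $c_t(i)=c_t(p(i))$. For a set $S$ of
indices, write $u_S=(u_r)_{r\in S}$.

\begin{thm}[Generic labels]\label{thm:labels}
For all large $q$, the colours and digits can be chosen with the following
properties.
\begin{enumerate}
\item[\rm(G1)] Each fibre of each $c_t$ contains at most $6N^6$ blocks. If
$S\subset R_0\cup R_1$ and $|S|\le13m$, each fibre of $u_S$ contains at most
$nq^{-|S|}\log^2n$ columns.
\item[\rm(G2)] If $Z\subset J$ and $|Z|\ge q$, then fewer than $\ell$ indices $r$
satisfy $|u_r(Z)|\le q^{1-\eps}$.
\item[\rm(G3)] Let $S_1,\dots,S_L\in\Sscr$. For $t\in[L]$ and $f\in[q]^{S_t}$, let
$\Lambda_t(f)\subset[N^6]$ have at most $N^{6-\eps}$ elements. Then fewer than
$N^{12-\eps/2}$ blocks $p$ admit a column $j$ such that
$c_t(p)\in\Lambda_t(u_{S_t}(j))$ for all $t\in[L]$.
\end{enumerate}
\end{thm}

The proof is in Appendix \ref{app:labels}. Property (G2) is a form of the familiar
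list-recovery property of random codes \citep[see][]{Vad12}.

\subsection{The two norms}

Fix labels as in Theorem \ref{thm:labels}. The space $X$ is $\K^I$ with the norm
\begin{equation}\label{eq:X}
\|x\|_X=\max\Big\{\max_{b\in[N^{12}]}\sum_{p(i)=b}|x_i|,\quad
N^{-5}\max_{t\in[L],\,c\in[N^6]}\sum_{c_t(i)=c}|x_i|,\quad
N^{-10}\sum_{i\in I}|x_i|\Big\}.
\end{equation}

\begin{definition}[Admissible set]
A set $W\subset J$ is admissible if $u_S$ is constant on $W$ for some $S\in\Sscr$,
and $u_T$ is injective on $W$ for every $T\in\Tscr$.
\end{definition}

Singletons are admissible, and an admissible set has at most $q^{6m}=N^6$ elements.
The space $Y$ is $\K^J$ with the norm
\begin{equation}\label{eq:Y}
\|y\|_Y=\max_{W\text{ admissible}}\ \sum_{j\in W}|y_j|.
\end{equation}
Both spaces are $n$-dimensional lattices. In both, the unit vectors have norm one
and the norm dominates the $\ell_\infty$ norm.

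\section{Asymptotic Bounds}\label{sec:theory}

We now show that no diagonal factorization of $X$ through $Y$ costs much less
than $N^7$.

\subsection{Assumptions}

We study a sequence of factorizations under the following conditions.

\begin{assumption}\label{as:spaces}
The integer $m\ge14$ is fixed. The spaces $X$ and $Y$ are given by \eqref{eq:X} and
\eqref{eq:Y}, with labels that satisfy {\rm(G1)--(G3)}.
\end{assumption}

\begin{assumption}\label{as:fact}
For infinitely many $q$, we are given a diagonal factorization $(A,B)$ of $X$
through $Y$ with $\|A\|=1$ and $\|B\|\le n$.
\end{assumption}

Assumption \ref{as:fact} loses nothing, since the factors can be rescaled and a
cost above $n$ already exceeds the bound we want. On subsets of $I\times J$ we use
the variables $i$, $j$, $p=p(i)$, $c_t=c_t(i)$ and $u_r=u_r(j)$.

\subsection{Test inequalities}

For a profile $H$ in these variables, define
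\begin{gather*}
\delta=H(j\mid i),\qquad w=H(i\mid p,j),\qquad g_S=H(j\mid i,u_S),\\
\varphi_S=\max\Big\{H(i\mid p,u_S),\ \max_tH(i\mid c_t,u_S)-5,\
H(i\mid u_S)-10\Big\}.
\end{gather*}
Thus a row of $\Gamma$ has about $N^\delta$ entries, of which about $N^{g_S}$ share
any one value of $u_S$ that occurs in that row. By \eqref{eq:count} and
\eqref{eq:X}, the set $U$ of rows that occur in a fibre of $u_S$ satisfies
\begin{equation}\label{eq:phi}
|U|=N^{H(i\mid u_S)+o(1)},\qquad \|\one_U\|_X=N^{\varphi_S+o(1)} .
\end{equation}

\begin{thm}\label{thm:tests}
Under Assumptions \ref{as:spaces} and \ref{as:fact}, along a subsequence there are
uniform sets $\Gamma\subset I\times J$ with profile $H$, and real numbers
$\alpha,\beta,\kappa$, such that
\[
\|B\|=N^{\kappa+o(1)},\qquad H(i)=13,\qquad \alpha+\beta\le\delta,
\]
and the following inequalities hold:
\begin{align}
\alpha&\ge\tfrac12g_T+\varphi_T\qquad\text{for all }T\in\Tscr,\tag{T1}\label{T1}\\
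\alpha&\ge\delta-\tfrac12\Big(5+\max_{S\in\Sscr}g_S\Big),\tag{T2}\label{T2}\\
\alpha&\ge w+\min_{S\in\Sscr}H(u_S)-5-\eps.\tag{T3}\label{T3}
\end{align}
Moreover, for every $S\subset R_1$ with $|S|\ge6m$,
\begin{equation}
\kappa\ge-\beta+\tfrac12g_S+H(i\mid u_S)-\varphi_S
-\max_{T\in\Tscr}H(j\mid u_S,u_T).\tag{T4}\label{T4}
\end{equation}
\end{thm}

The set $\Gamma$ consists of positions at which $|a_{ij}|=N^{-\alpha+o(1)}$ and
$|b_{ji}|=N^{-\beta+o(1)}$. The first three inequalities say that these entries of
$A$ are small. The large diagonal then forces the entries of $B$ to be large, and
\eqref{T4} turns this into a lower bound on $\|B\|$.

\subsection{Distance estimates}

We first give the result for the pair $(X,Y)$.

\begin{thm}\label{thm:main}
Under Assumption \ref{as:spaces}, for all large $q$, every diagonal factorization
of $X$ through $Y$ has cost at least $N^{7-24/m}$. Moreover,
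\[
N^{7-24/m}\le d(X,Y)\le C_mN^7,
\]
where $C_m$ depends only on $m$.
\end{thm}

Letting $m$ grow and filling in the remaining dimensions gives \eqref{eq:main}.

\begin{corollary}\label{cor:main}
For every $\eta>0$ and every sufficiently large integer $k$, there are two
$k$-dimensional spaces over $\K$ with $1$-unconditional bases whose Banach--Mazur
distance is at least $k^{7/13-\eta}$.
\end{corollary}

Theorems \ref{thm:tests} and \ref{thm:main} and Corollary \ref{cor:main} are proved
in Appendix \ref{app:main}.

\begin{remark}
The proof of Theorem \ref{thm:main} has a dense regime, $\delta\ge6$, and a sparse
regime, $\delta<6$. In the dense regime the operator may be adapted to some of the
partitions $u_S$. We exchange digits one at a time until we reach a partition with
the right amount of adaptation for \eqref{T4}. This is why $\Sscr$ contains all
$6m$-subsets of $R_1$. In the sparse regime the difficulty is that the diagonal may
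be carried by very few columns, since nothing forces $H(j)=13$. The blocks and
colours of $X$ deal with this through \eqref{T1} and \eqref{T3}.
\end{remark}

\begin{remark}
Together with the bound of \citet{LS86}, Corollary \ref{cor:main} gives
$n^{7/13-o(1)}\le D_n\le n^{\alpha_{\rm LS}+o(1)}$. We make no claim that either
exponent is sharp for $D_n$. By the upper bound in Theorem \ref{thm:main}, a larger
lower bound would require different spaces.
\end{remark}

\appendix
\section{Proofs}\label{app:proofs}

We use Chernoff's bound in the following form. If $\zeta$ is a sum of independent
indicators, then
\begin{equation}\label{eq:chernoff}
\Pr(\zeta\ge z)\le2^{-z}\qquad\text{for all } z\ge6\,\mathbb E\zeta .
\end{equation}

\subsection{Proof of Theorem \ref{thm:labels}}\label{app:labels}

Choose all the values $c_t(p)$ and $u_r(j)$ independently and uniformly. We show
that each property fails with probability $o(1)$.

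\medskip\noindent Step 1. A given value of $c_t$ is taken on $N^6$ blocks in
expectation. A given value of $u_S$ is taken on $nq^{-|S|}\ge1$ columns in
expectation. There are $O(n)$ such values in total, so (G1) follows from
\eqref{eq:chernoff} and a union bound.

\medskip\noindent Step 2. Fix $\ell$ indices $r$ and, for each of them, a list of at
most $q^{1-\eps}$ digits. A column has all its $\ell$ digits in the respective lists
with probability at most $q^{-\eps\ell}=N^{-14}$. The probability that at least $q$
columns do so is at most $n^qN^{-14q}=N^{-q}$. The indices and lists can be chosen
in $\exp(O(q^{1-\eps}\log q))$ ways. A union bound gives (G2).

\medskip\noindent Step 3. Condition on the digits, and fix the sets $S_t$ and the
lists $\Lambda_t(f)$. A block admits a column as in (G3) with probability at most
$nN^{-\eps L}=N^{-1}$, and these events are independent over the blocks. The
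expected number of such blocks is at most $N^{11}$. By \eqref{eq:chernoff}, there
are $N^{12-\eps/2}$ or more of them with probability at most $2^{-N^{12-\eps/2}}$.
There are $LN^6$ lists, so the sets and lists can be chosen in
$\exp(O(N^{12-\eps}\log N))$ ways. A union bound gives (G3). \qed

\subsection{Proofs of Theorems \ref{thm:tests}, \ref{thm:main} and Corollary
\ref{cor:main}}\label{app:main}

Let $H$ be the profile of a uniform sequence $\Gamma\subset I\times J$ with
$H(i)=13$. We first record what (G1)--(G3) say about $H$. The definitions and (G1)
give $H(c_t)\le6$, $H(p\mid c_t)\le6$ and $H(i\mid p)\le1$. These three numbers add
up to $H(i)=13$, so
\begin{equation}\label{eq:rows}
H(c_t)=6,\quad H(p\mid c_t)=6,\quad H(p)=12,\quad H(i\mid p)=1,\quad H(i\mid c_t)=7 .
\end{equation}
Since $q=N^\eps$, we also have
\begin{equation}\label{eq:cols}
H(u_S)\le\eps|S|,\qquad H(j\mid u_S)\le13-\eps|S|\qquad(|S|\le13m).
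\end{equation}
As $u_S$ is a function of $j$, expanding $H(i,j\mid u_S)$ by the chain rule gives
\begin{equation}\label{eq:chain}
H(i\mid u_S)+g_S=13+\delta-H(u_S)=H(j\mid u_S)+H(i\mid j).
\end{equation}

The first lemma finds digits that reveal almost as much as possible about the
column.

\begin{lemma}\label{lem:digits}
Let $V_1,\dots,V_k$ be sets of variables, let $R$ be a set of at least $k\ell+7m$
digit indices, and let $s$ be an integer with $0\le s\le7m$. Then there is
$S\subset R$ with $|S|=s$ and
\[
H(j\mid V_a,u_S)\le\big(H(j\mid V_a)-\eps s\big)_++7\eps\qquad(a=1,\dots,k).
\]
\end{lemma}

\begin{proof}
We add indices one at a time, maintaining
\[
H(j\mid V_a,u_S)\le\max\{\eps,\ H(j\mid V_a)-(1-\eps)\eps|S|\}\qquad(a=1,\dots,k).
\]
This holds for $S=\emptyset$, and it implies the claim because $\eps s\le7$.

Suppose that it holds for some $S$ with $|S|<s$. Consider an $a$ with
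$H(j\mid V_a,u_S)>\eps$, and call $r$ \emph{bad for $a$} if
$H(u_r\mid V_a,u_S)<(1-\eps)\eps$. Let $Z$ be the set of columns in one fibre of
$(V_a,u_S)$. By \eqref{eq:count}, for large $q$ we have $|Z|\ge q$, and
$|u_r(Z)|\le q^{1-\eps}$ for every bad $r$. By (G2), fewer than $\ell$ indices are
bad for $a$.

Hence some $r\in R\setminus S$ is bad for none of these $a$. For each of them,
\[
H(j\mid V_a,u_S,u_r)=H(j\mid V_a,u_S)-H(u_r\mid V_a,u_S)
\le H(j\mid V_a,u_S)-(1-\eps)\eps .
\]
For every other $a$, the left side stays at most $\eps$. So we may add $r$ to $S$.
\end{proof}

The second lemma finds one colour that is almost independent of every $u_S$ with
$S\in\Sscr$.

\begin{lemma}\label{lem:colour}
There is $t\in[L]$ such that $H(u_S\mid c_t)\ge H(u_S)-\eps$ for all $S\in\Sscr$.
\end{lemma}

\begin{proof}
Otherwise, for each $t$ some $S_t\in\Sscr$ violates the inequality. By
\eqref{eq:rows},
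\[
H(c_t\mid u_{S_t})=H(c_t)+H(u_{S_t}\mid c_t)-H(u_{S_t})<6-\eps .
\]
Let $\Lambda_t(f)=\{c_t(i):(i,j)\in\Gamma,\ u_{S_t}(j)=f\}$. By \eqref{eq:count},
these sets have at most $N^{6-\eps}$ elements for large $q$. Every
$(i,j)\in\Gamma$ satisfies $c_t(p(i))\in\Lambda_t(u_{S_t}(j))$ for all $t$. Since
$N^{12-o(1)}$ blocks occur in $\Gamma$, this contradicts (G3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tests}]
\noindent Step 1: the set $\Gamma$. We have $|a_{ij}|\le1$, $|b_{ji}|\le n$ and
$1\le\|B\|\le n$. At least $n/2$ rows satisfy $\sum_j|a_{ij}b_{ji}|\ge1$. In such a
row, the terms smaller than $1/(2n)$ contribute at most $1/2$. Every other term has
$|a_{ij}|\ge1/(2n^2)$ and $|b_{ji}|\ge1/(2n)$. These terms fall into
$Q=O(\log^2n)$ classes
\[
\lambda\le|a_{ij}|<2\lambda,\qquad \mu\le|b_{ji}|<2\mu,
\]
where $\lambda$ and $\mu$ are powers of two. Some class contributes at least
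$1/(2Q)$ to the row, and so has at least $d=\lceil1/(8Q\lambda\mu)\rceil$ entries in
that row. One class does so for at least $n/(2Q)$ rows. Let $\Gamma_0$ consist of
exactly $d$ positions of this class from each of these rows.

Apply Lemma \ref{lem:uniform} to $\Gamma_0$, with one map for each set of
variables. We obtain uniform sets $\Gamma\subset\Gamma_0$ with
$|\Gamma|=dN^{13-o(1)}$. Pass to a subsequence along which the profile exists and
\[
\lambda=N^{-\alpha+o(1)},\qquad\mu=N^{-\beta+o(1)},\qquad\|B\|=N^{\kappa+o(1)}.
\]
Each row has at most $d$ positions in $\Gamma$, so $H(i)=13$. It follows that
$\delta=H(i,j)-13=\lim\log_Nd\ge\alpha+\beta$.

\medskip\noindent Step 2: proof of \eqref{T1}. Fix a value $f$ taken by $u_T$ on
$\Gamma$, and let $W=\{j\in J:u_T(j)=f\}$. An admissible set meets $W$ at most once,
so $\|\one_W\|_Y=1$. Let $U$ be the set of rows in the fibre $\{u_T=f\}$ of
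$\Gamma$. Each of them has $N^{g_T+o(1)}$ positions in this fibre. So the square
function of $A$ on $W$ is at least $\lambda N^{g_T/2-o(1)}\one_U$. Now
\eqref{eq:square} and \eqref{eq:phi} give $-\alpha+g_T/2+\varphi_T\le0$.

\medskip\noindent Step 3: proof of \eqref{T2}. Fix a block that occurs in $\Gamma$.
Let $U$ be its set of $N$ rows, so that $\|\one_U\|_{X^*}\le1$. Let $Z$ be the set
of columns in the corresponding fibre of $p$. Since
$H(j\mid p)=H(i,j\mid p)-w=1+\delta-w$, we have $|Z|=N^{1+\delta-w+o(1)}$.

Put $M=\max_{S\in\Sscr}g_S$. For $S\in\Sscr$,
\[
H(j\mid p,u_S)=H(i\mid p,u_S)+g_S-w\le1+M-w .
\]
An admissible set lies in a fibre of some $u_S$ with $S\in\Sscr$ and has at most
$N^6$ elements. Therefore
\[
\|\one_Z\|_Y\le N^{\min\{6,\,1+M-w\}+o(1)}\le N^{(7+M-w)/2+o(1)} .
\]
The square function of $A^*:X^*\to Y^*$ on $U$ is at least
$\lambda N^{w/2-o(1)}\one_Z$. By \eqref{eq:square} and \eqref{eq:dual},
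\[
-\alpha+\tfrac12w+(1+\delta-w)-\tfrac12(7+M-w)\le0 .
\]
The terms in $w$ cancel, and this is \eqref{T2}.

\medskip\noindent Step 4: proof of \eqref{T3}. Put $h=\min_{S\in\Sscr}H(u_S)\le6$.
Take $t$ from Lemma \ref{lem:colour}, and fix a value $c$ taken by $c_t$ on
$\Gamma$. By \eqref{eq:rows}, $N^{6+o(1)}$ blocks $b$ with $c_t(b)=c$ occur in
$\Gamma$. For each of them, independently, pick a uniformly random point of the
fibre $\{p=b\}$ and let $j(b)$ be its column.

Fix $S\in\Sscr$ and $f\in[q]^S$. The fibres of $p$ have $|\Gamma|N^{-12+o(1)}$
points, and those of $(c_t,u_S)$ have $|\Gamma|N^{-6-H(u_S\mid c_t)+o(1)}$ points.
So the expected number of our blocks $b$ with $u_S(j(b))=f$ is at most
\[
N^{6-H(u_S\mid c_t)+o(1)}\le N^{6-h+\eps+o(1)} .
\]
Here $6-h+\eps\ge\eps$, and there are $O(N^6)$ pairs $(S,f)$. By
\eqref{eq:chernoff}, we can choose the columns $j(b)$ so that all these numbers are
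at most $N^{6-h+\eps+o(1)}$. The set $Z$ of chosen columns then satisfies
$\|\one_Z\|_Y\le N^{6-h+\eps+o(1)}$.

Each of our blocks $b$ contains $N^{w+o(1)}$ rows $i$ with $(i,j(b))\in\Gamma$. Thus
the square function of $A$ on $Z$ is at least $\lambda$ on $N^{6+w-o(1)}$ rows, all
with $c_t(i)=c$. The middle term of \eqref{eq:X}, together with \eqref{eq:square},
gives $-\alpha+6+w-5\le6-h+\eps$. This is \eqref{T3}.

\medskip\noindent Step 5: proof of \eqref{T4}. Fix a fibre of $u_S$ in $\Gamma$, with
set of rows $U$ and set of columns $W$. Put $\theta=\max_{T\in\Tscr}H(j\mid u_S,u_T)$.
Since $S$ contains a member of $\Sscr$, Lemma \ref{lem:cover} and \eqref{eq:count}
give $\|\one_W\|_{Y^*}\le N^{\theta+o(1)}$. The square function of $B^*:Y^*\to X^*$
on $W$ is at least $\mu N^{g_S/2-o(1)}\one_U$. By \eqref{eq:dual} and
\eqref{eq:phi}, we have $\|\one_U\|_{X^*}\ge N^{H(i\mid u_S)-\varphi_S-o(1)}$. Now
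\eqref{eq:square} gives
\[
-\beta+\tfrac12g_S+H(i\mid u_S)-\varphi_S\le\kappa+\theta .\qedhere
\]
\end{proof}

We next combine the four inequalities.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the bound on the cost fails for infinitely many $q$. After rescaling,
Assumption \ref{as:fact} holds, and Theorem \ref{thm:tests} applies with
$\kappa\le7-24\eps$. Steps 1--3 show that $\kappa\ge7-23\eps$, which is a
contradiction. Step 4 proves the upper bound on $d(X,Y)$.

\medskip\noindent Step 1: a bound on $\beta$. Lemma \ref{lem:digits}, with $k=1$,
$V_1=\{i\}$, $R=R_0$ and $s=6m$, gives $T\in\Tscr$ with $g_T\le(\delta-6)_++7\eps$.
By \eqref{eq:cols} and \eqref{eq:chain},
$\varphi_T\ge H(i\mid u_T)-10\ge\delta-3-g_T$. So \eqref{T1} gives
$\alpha\ge\delta-3-g_T/2$, and hence
\begin{equation}\label{eq:beta}
\beta\le\delta-\alpha\le3+\tfrac12(\delta-6)_++4\eps .
\end{equation}

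\medskip\noindent Step 2: the dense regime $\delta\ge6$. Let $G$ be the maximum of
$g_S$ over the sets $S\subset R_1$ of size $7m$. Adding one index to $S$ lowers $g_S$
by at most $\eps$, and removing one does not lower it. In particular,
$G\ge\max_{S\in\Sscr}g_S-1$. So \eqref{T2} gives $\beta\le\delta-\alpha\le3+G/2$.
Combining this with \eqref{eq:beta},
\begin{equation}\label{eq:gamma}
\beta\le3+\tfrac12\gamma+4\eps,\qquad\text{where }\gamma=\min\{G,\delta-6\}.
\end{equation}

We claim that some $S\subset R_1$ of size $7m$ satisfies
\begin{equation}\label{eq:window}
\gamma\le g_S\le\delta-6+7\eps .
\end{equation}
If $G\le\delta-6+7\eps$, take a maximizer. Otherwise, Lemma \ref{lem:digits} gives a
set $S'\subset R_1$ of size $7m$ with
$g_{S'}\le(\delta-7)_++7\eps\le\delta-6+7\eps$. Move from a maximizer to $S'$ by
exchanging one index at a time. Each exchange lowers $g_S$ by at most $\eps$. The
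first set on this path with $g_S\le\delta-6+7\eps$ therefore has
$g_S\ge\delta-6\ge\gamma$. This proves the claim.

Take $S$ as in \eqref{eq:window} and put $\nu=H(i\mid u_S)$. By \eqref{eq:cols} and
\eqref{eq:chain}, we have $\nu\ge6+\delta-g_S\ge12-7\eps$. By \eqref{eq:rows}, we
have $\varphi_S\le\max\{2,\nu-10\}$, so $\nu-\varphi_S\ge10-7\eps$. For
$T\in\Tscr$, the set $S\cup T$ has $13m$ elements, so $H(j\mid u_S,u_T)=0$ by
\eqref{eq:cols}. Now \eqref{T4} and \eqref{eq:gamma} yield
\[
\kappa\ge-\beta+\tfrac12\gamma+10-7\eps\ge7-11\eps .
\]

\medskip\noindent Step 3: the sparse regime $\delta<6$. Here $\beta\le3+4\eps$ by
\eqref{eq:beta}. Define
\[
\xi=\max\Big\{w,\ \max_tH(i\mid c_t,j)-5\Big\},\qquad
\tau=\max_{T\in\Tscr}\big(H(j\mid u_T)-6\big)_+ .
\]
By \eqref{eq:cols}, we have $0\le\tau\le1$. We first show that
\begin{equation}\label{eq:alpha}
\alpha\ge\xi+\tau-\eps .
\end{equation}
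Since $u_T$ is a function of $j$, we have $\varphi_T\ge\xi$. So \eqref{T1} gives
\begin{equation}\label{eq:first}
\alpha\ge\xi+\tfrac12g_T\qquad\text{for all }T\in\Tscr .
\end{equation}
This proves \eqref{eq:alpha} when $\tau=0$. When $\tau>0$, fix $T\in\Tscr$ with
$H(j\mid u_T)=6+\tau$, and consider two cases.

If $\xi=w$, note that for every $S\in\Sscr$, by \eqref{eq:cols},
\[
H(u_S)\ge H(u_S\mid u_T)=H(j\mid u_T)-H(j\mid u_S,u_T)\ge5+\tau .
\]
Then \eqref{T3} gives \eqref{eq:alpha}.

If $\xi>w$, then $H(i\mid j)\ge\max_tH(i\mid c_t,j)=5+\xi$. By \eqref{eq:chain}, we
get $H(i\mid u_T)\ge11+\tau+\xi-g_T$. Using $\varphi_T\ge H(i\mid u_T)-10$ in
\eqref{T1} gives $\alpha\ge1+\tau+\xi-g_T/2$. The average of this inequality and
\eqref{eq:first} is $\alpha\ge\xi+(1+\tau)/2$. Since $\tau\le1$, this implies
\eqref{eq:alpha}.

Now apply Lemma \ref{lem:digits} with $R=R_1$, with $s=\lceil(6+\tau)m\rceil\le7m$,
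and with the $L+2+|\Tscr|$ sets of variables
\[
i,\qquad p,\qquad c_t\ \ (t\in[L]),\qquad u_T\ \ (T\in\Tscr).
\]
Let $S$ be the resulting set. Put $\sigma=\eps s\in[6+\tau,6+\tau+\eps]$ and
$\nu=H(i\mid u_S)$. Since $\delta<\sigma$ and $H(j\mid u_T)\le\sigma$ for all
$T\in\Tscr$, the lemma, \eqref{eq:cols} and \eqref{eq:chain} give
\begin{equation}\label{eq:generic}
g_S\le7\eps,\qquad\max_{T\in\Tscr}H(j\mid u_S,u_T)\le7\eps,\qquad
\nu\ge13+\delta-\sigma-7\eps .
\end{equation}
For $V=p$ and for $V=c_t$, the lemma also gives
\[
H(i\mid V,u_S)\le H(j\mid V,u_S)+H(i\mid V,j)
\le\max\{H(i\mid V,j),\ H(i,j\mid V)-\sigma\}+7\eps .
\]
By \eqref{eq:rows}, $H(i,j\mid p)=1+\delta$ and $H(i,j\mid c_t)=7+\delta$. Therefore
\[
\varphi_S\le\max\{\xi+7\eps,\ \ 2+\delta-\sigma+7\eps,\ \ \nu-10\}.
\]
By \eqref{eq:generic} and $m\ge14$, the middle term is at most
$\nu-11+14\eps\le\nu-10$. Hence $\nu-\varphi_S\ge\min\{10,\ \nu-\xi-7\eps\}$.
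Inserting this and \eqref{eq:generic} into \eqref{T4}, and using $g_S\ge0$, we obtain
\[
\kappa\ge\min\{10-\beta-7\eps,\ \ 13+(\delta-\beta)-\sigma-\xi-21\eps\}.
\]
The first term is at least $7-11\eps$. In the second, we have
$\delta-\beta\ge\alpha\ge\xi+\tau-\eps$ by \eqref{eq:alpha}, and
$\sigma\le6+\tau+\eps$. So the second term is at least $7-23\eps$. This completes
the proof of the lower bounds.

\medskip\noindent Step 4: the upper bound. Identify $J$ with $I$ by a uniformly
random bijection, and fix $S\in\Sscr$. By (G1), a fibre of $u_{S\cup T}$ with
$T\in\Tscr$ has at most $N\log^2n$ columns, and a colour class
$C=\{i:c_t(i)=c\}$ has density at most $6N^{-6}$ in $I$. The two share five or more
points with probability at most $(6N^{-5}\log^2n)^5$. There are $O(N^{18})$ such
pairs, so we can fix a bijection for which this never happens.

Split a colour class $C$ according to the $N^6$ values of $u_S$. Applying Lemma
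\ref{lem:cover} to each part gives $\|\one_C\|_{Y^*}\le4|\Tscr|N^6$. Likewise, split
$J$ according to the $N^7$ values of $u_{S'}$, where $S\subset S'\subset R_1$ and
$|S'|=7m$. Then (G1) and Lemma \ref{lem:cover} give
$\|\one_J\|_{Y^*}=O(N^7\log^2n)$. The indicator of a block has $Y^*$-norm at most
$N$. By \eqref{eq:X}, these three bounds give $\|y\|_X\le C_mN\|y\|_Y$. Conversely,
$\|x\|_Y\le N^6\|x\|_\infty\le N^6\|x\|_X$. Hence $d(X,Y)\le C_mN^7$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Fix $m\ge14$ with $24/(13m)<\eta$. Given a large $k$, choose $q$ with
$n=q^{13m}\le k<(q+1)^{13m}$. Then $k\le2n$. Let $Y_0$ be the span of the first
$k-n$ unit vectors of $Y$, and put
\[
X'=X\oplus_\infty\ell_\infty^{\,k-n},\qquad Y'=Y\oplus_\infty Y_0 .
\]
These are $k$-dimensional lattices.

Let $\Theta:Y'\to X'$ be an isomorphism. The identity of $Y'$ is the sum of the two
coordinate projections onto its summands, and each of them factors through $Y$ by
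contractions. Insert this sum between $\Theta$ and $\Theta^{-1}$, restrict to $X$ and
project onto $X$. This gives
\[
\mathrm{Id}_X=A_1B_1+A_2B_2,
\]
where $A_a:Y\to X$ and $B_a:X\to Y$ satisfy $\|A_a\|\le\|\Theta\|$ and
$\|B_a\|\le\|\Theta^{-1}\|$. For one $a\in\{1,2\}$, at least half of the diagonal
entries of $A_aB_a$ have modulus at least $1/2$. Then $(2A_a,B_a)$ is a diagonal
factorization, and Theorem \ref{thm:main} gives
\[
d(X',Y')\ge\tfrac12N^{7-24/m}\ge\tfrac12(k/2)^{7/13-24/(13m)} .
\]
For large $k$ this is at least $k^{7/13-\eta}$.
\end{proof}

\subsection{Auxiliary lemmas}

The next lemma is a weak form of the decomposition theorem of \citet{ANSTV07}.

\begin{lemma}\label{lem:uniform}
Let $f_1,\dots,f_k$ be maps on a nonempty finite set $\Gamma_0$, and let
$\Delta=(1+\log_2|\Gamma_0|)^k$. There is $\Gamma\subset\Gamma_0$ with
$|\Gamma|\ge|\Gamma_0|/(2\Delta)$ such that, for each $a$, the sizes of any two
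fibres of $f_a$ in $\Gamma$ differ by a factor of at most $4k\Delta$.
\end{lemma}

\begin{proof}
Classify the points of $\Gamma_0$ by the integers $e_1,\dots,e_k$ for which their
$f_a$-fibre in $\Gamma_0$ has size in $[2^{e_a},2^{e_a+1})$. The largest class
$\Gamma_1$ has at least $|\Gamma_0|/\Delta$ points, and $f_a$ takes at most
$2^{-e_a}|\Gamma_0|$ values on it.

Starting from $\Gamma_1$, repeatedly delete any fibre of any $f_a$ that has fewer
than $2^{e_a}/(2k\Delta)$ remaining points. Each value of each $f_a$ is deleted at
most once, so at most $|\Gamma_0|/(2\Delta)$ points are removed in total. In the
remaining set, every fibre of $f_a$ has between $2^{e_a}/(2k\Delta)$ and
$2^{e_a+1}$ points.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $W\subset J$ and $z\ge1$. Suppose that $u_S$ is constant on $W$ for some
$S\in\Sscr$, and that for each $T\in\Tscr$ the map $u_T$ takes each value at most
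$z$ times on $W$. Then $\|\one_W\|_{Y^*}\le|\Tscr|z$.
\end{lemma}

\begin{proof}
Join two columns of $W$ when some $u_T$ with $T\in\Tscr$ agrees on them. This graph
has maximum degree at most $|\Tscr|(z-1)$. Greedy colouring partitions $W$ into at
most $|\Tscr|z$ independent sets. Each of them is admissible, so its indicator has
$Y^*$-norm at most one by \eqref{eq:Y}.
\end{proof}

\end{document}
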